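\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[On the selection of Saffman--Taylor fingers]{On the selection of Saffman--Taylor fingers: Quantisation of the width and instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
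We study fingers which advance steadily along a Hele-Shaw channel with small surface tension $\e^2$. We prove that their relative widths obey the rule $(2\lambda-1)^{3/4}=\e\,(n+4/7+o(1))$, and that every large integer $n$ compatible with a bound $\lambda\le\lambda_1<1$ occurs. We then show that all fingers with large $n$ are linearly unstable. Thus the widths become dense in $[1/2,1]$ as $\e\to0$, but in this range a finger can be stable only if $\lambda=1/2+O(\e^{4/3})$.
\end{abstract}

\maketitle

\section{Introduction}
The displacement of one fluid by another in a porous medium or a Hele-Shaw cell is described by the model of Muskat \cite{M}. If the driving fluid is the less viscous one and moves fast enough, the flat front breaks up into fingers. This is why injected water may bypass much of the oil in a reservoir. Saffman and Taylor \cite{ST} observed that in a long channel a single finger survives, and that it fills one half of the channel when surface tension is weak. Neglecting surface tension, however, they found an explicit finger of every relative width $\lambda\in(0,1)$. To account for the value $1/2$ is known as the selection problem.

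The accepted explanation rests on numerics and formal asymptotics, and it has two parts. First, surface tension reduces the continuum of fingers to a discrete family $\lambda_0<\lambda_1<\dots$. This was found numerically in \cite{MS,VB} and traced to exponentially small terms in \cite{CDHPP,HL,Sh,T1}; see \cite{CHDPP,Ch} for the asymptotic law of the widths. Each branch tends to $1/2$, but at any small surface tension there are still fingers of almost every width above $1/2$. The second part is therefore indispensable: the higher branches are unstable, as was argued in \cite{BPS,KL,T2}.

Rigorous results are much scarcer. Escher and Matioc \cite{EM} showed that the Muskat problem with surface tension is parabolic near flat interfaces. They obtained periodic fingers by bifurcation and proved that those of small amplitude are unstable; the global branches are described in \cite{EEM}. These fingers are at rest or are carried along by a uniform flow, so they do not penetrate the displaced fluid. For penetrating fingers the closest work is that of Tanveer and Xie. In \cite{TX} they exclude, for small surface tension and in a suitable class of profiles, fingers of a fixed width $\lambda<1/2$. In \cite{XT} they show that, for $\lambda$ close to $1/2$, fingers exist precisely when a Stokes constant depending on a parameter vanishes. The zeros of this constant are taken from numerical and formal calculations. We know of no rigorous result on the instability of Saffman--Taylor fingers with surface tension.

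In this paper we prove both statements for all branches of large index, without numerical input. Theorem \ref{T:1} gives the existence of the fingers and the law which their widths satisfy. Theorem \ref{T:2}, our main result, shows that they are linearly unstable, with arbitrarily many unstable modes. Both hold uniformly from any fixed width below $1$ down to $\lambda=1/2+K\e^{4/3}$, where $\e^2$ is the dimensionless surface tension. Hence stability forces the value $1/2$, with the predicted exponent, cf. Corollary \ref{C:1}. We do not prove that the narrowest finger is stable.

Two ideas are borrowed. We relax the problem at the tip, in the spirit of \cite{VB,XT}, and we measure the defect by comparing two solutions near a complex turning point, as in \cite{CDHPP,KS,G}. The instability comes from a resonance. Every finger carries an exponentially small capillary wave, and this wave drives the linearised equation along the whole path from the turning point to the tip. The accumulated effect dominates the unknown contribution of the turning point, and it leads to an explicit dispersion relation.

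The paper is organised as follows. Section 2 contains the model and the main results. In Section 3 we solve the relaxed versions of the steady problem and of the eigenvalue problem. Section 4 is devoted to the proof of Theorem \ref{T:1}, and in Section 5 we establish the instability.

\section{Mathematical model and the main results}
Consider the channel $\{z=x+iy:|y|<\pi\}$. A fluid of negligible viscosity enters from the left and displaces a viscous fluid, which occupies $\Omega(t)$. Let $\Gamma(t)$ be the interface, $\mathbf n$ its unit normal pointing into $\Omega(t)$, and $\kappa$ its curvature, which is positive for a convex finger. By Darcy's law and the Laplace--Young condition, the velocity potential satisfies
\begin{equation}\label{eq:HS}
\left\{\begin{array}{rcll}
\Delta\phi&=&0&\text{in }\Omega(t),\\
\partial_y\phi&=&0&\text{on }|y|=\pi,\\
\phi&=&\gamma\kappa&\text{on }\Gamma(t),\\
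V_{\mathbf n}&=&\partial_{\mathbf n}\phi&\text{on }\Gamma(t).
\end{array}\right.
\end{equation}
Here $\gamma>0$ is the surface tension coefficient and $V_{\mathbf n}$ is the normal velocity. We require $\nabla\phi\to(V,0)$ as $x\to+\infty$ and $\nabla\phi\to0$ as $x\to-\infty$. All interfaces are symmetric in $y$. A finger which advances with speed $U$ fills the fraction $\lambda=V/U$ of the channel. We rescale time so that $U=1$, and we set
\[
\e^2:=\gamma/U,\qquad p:=2\lambda-1,\qquad N:=p^{3/4}/\e .
\]
From now on $\lambda_1\in(1/2,1)$ denotes an arbitrary fixed bound for the width, and $p_1:=2\lambda_1-1$.

\subsection{Parametrising the boundary}
We write $\Omega(t)$ as the conformal image $z(\zeta,t)$ of the slit unit disc $\D\setminus(-1,0]$. The two sides of the slit correspond to the walls, $\zeta=0$ to $x=+\infty$, and $\zeta=1$ to the tip. The unit circle is parametrised by
\[
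\zeta=\frac{1-i\xi}{1+i\xi},\qquad \xi=\sinh s,\qquad s\in\R .
\]
Then $\mathbf n$, regarded as a complex number, equals $\psi:=-iz_s/|z_s|$. If $w$ is the complex potential, the conditions on $\Gamma(t)$ read
\begin{equation}\label{eq:PG}
\re w=\e^2\kappa[z],\qquad \im(\overline{z_t}z_s)=\im w_s,\qquad\text{where }\ \kappa[z]=\frac{\im(z_{ss}\overline{z_s})}{|z_s|^3}.
\end{equation}
For a finger $z=t+Z(\zeta)$, the second equation says that $Z-w$ is real on the circle. The conditions at infinity then give, up to a translation,
\[
Z=Z_p+\omega,\qquad w=-\lambda\log\zeta+\omega,\qquad Z-w=W,
\]
where $\omega$ is holomorphic in $\D$ and
\[
Z_p:=-\log\zeta+(1-p)\log(1+\zeta),\qquad W:=\frac{1-p}{2}\log\frac{(1+\zeta)^2}{\zeta}.
\]
The map $Z_p$ is the solution of Saffman and Taylor. We are left with the problem of McLean and Saffman \cite{MS} in the form
\begin{equation}\label{eq:S}
\re\omega=\e^2\kappa[Z_p+\omega]\qquad\text{on }\partial\D .
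\end{equation}
We linearise \eqref{eq:PG} at fixed $V$, perturbing $z$ by $e^{\Lambda t}f$ and $w$ by $e^{\Lambda t}\varpi$. With $\kappa'$ denoting the Fr\'echet derivative, this gives
\begin{equation}\label{eq:E}
\re\varpi=\e^2\kappa'[Z]f,\qquad \im\big(f_s-\varpi_s-\Lambda\overline{Z_s}f\big)=0 .
\end{equation}

Let $\tau:=1-\lambda_1$. We denote by $X^j$ the real space of all $u:\R\to\mathbb C$ with $u(-s)=\overline{u(s)}$ and $\|u\|_j:=\|(\cosh s)^\tau u\|_{H^j}<\infty$. The subspace $\cH^j$ consists of the boundary values of functions in the Hardy space of $\D$. On $\R\oplus\cH^j$ we use the sum norm, again denoted by $\|\cdot\|_j$.

\begin{defn}
A \emph{finger} is a solution $\omega\in\cH^2$ of \eqref{eq:S}. It is called \emph{regular} if its curvature satisfies $\|\kappa\|_2\le\e^{-1/2}$. A number $\Lambda>0$ is an \emph{eigenvalue} if \eqref{eq:E} has a solution $(f,\varpi)\in(\R\oplus\cH^4)\times\cH^2$ whose normal displacement $\re(\overline\psi f)$ does not vanish identically. In this case the finger is \emph{linearly unstable}.
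\end{defn}

Any family of fingers whose curvature is bounded in $X^2$ is regular for small $\e$. The normal displacement of an eigenfunction decays exponentially along the sides of the finger.

\begin{thm}[Quantisation of the width]\label{T:1}
Given $\delta\in(0,1/2)$, there is $N_0$ such that the following holds for all $\e>0$.
\begin{enumerate}
\item[(i)] If a regular finger has width $\lambda\in(1/2,\lambda_1]$ and $N\ge N_0$, then
\begin{equation}\label{eq:Q}
\Big|\frac{(2\lambda-1)^{3/4}}{\e}-n-\frac47\Big|<\delta\qquad\text{for some }n\in\mathbb N .
\end{equation}
\item[(ii)] For every integer $n\ge N_0$ with $(n+2)\e\le p_1^{3/4}$ there is a regular finger which satisfies \eqref{eq:Q}.
\end{enumerate}
\end{thm}

\begin{thm}[Instability]\label{T:2}
Given $m\in\mathbb N$, there is $N_0$ such that every regular finger with $\lambda\in(1/2,\lambda_1]$ and $N\ge N_0$ has at least $m$ distinct eigenvalues in $(1,\infty)$.
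\end{thm}

Since $N\ge N_0$ means $2\lambda-1\ge(N_0\e)^{4/3}$, we obtain at once:

\begin{cor}[Selection]\label{C:1}
There is $K>0$ such that, for all small $\e$, regular fingers with $1/2<\lambda\le1/2+K\e^{4/3}$ exist, and every regular finger with $1/2+K\e^{4/3}<\lambda\le\lambda_1$ is linearly unstable.
\end{cor}

\begin{rem}
Theorem \ref{T:1} also provides travelling fingers for the two-phase Muskat problem with gravity. Let the driving fluid have viscosity $\mu_-$ and density $\rho_-$, and let it lie below the displaced one, with constants $\mu_+,\rho_+$. As noted in \cite{ST}, the driving fluid may translate rigidly. Subtracting a linear function from the potential then leads to \eqref{eq:S} with
\[
\e^2=\frac{k\gamma}{(\mu_+-\mu_-)U+kg(\rho_+-\rho_-)},
\]
where $k$ is the permeability and $g$ is the gravity constant. Theorem \ref{T:2} concerns only the classical case \eqref{eq:HS}.
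\end{rem}

\section{The relaxed problems}
In what follows $C$ and $c$ are positive constants independent of $\e$ and of $p\in[0,p_1]$. Statements about $\|\cdot\|_j$ hold for each fixed $j$ once $\e$ is small. We also use the norms $\|u\|_{j,\e}:=\sum_{i\le j}\e^i\|\partial_s^iu\|_0$.

The Cauchy projection onto $\cH^j$ is
\[
Pu(s)=\frac{u(s)}2-\frac1{2\pi i}\,\mathrm{PV}\!\int_\R\frac{\cosh s'}{\sinh s'-\sinh s}\,u(s')\,ds' .
\]
It satisfies $\re 2PF=F$ for real $F$, and $2P\re f=f$ for $f\in\cH^j$. Subtract from the kernel a cut-off of $1/(s'-s)$. The remainder is smooth, and all its derivatives are $O(\min\{1,\cosh s'/\cosh s\})$. Since $0<\tau<1$, Schur's test shows that $P$ is bounded on $X^j$. It also shows that, up to a smoothing operator, $P$ is the projection onto negative frequencies. In particular, the commutator of $P$ with a differential operator is smoothing, provided the coefficients have bounded derivatives.

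The normal of $Z_p$ is $e^{i\vartheta}$, where $\tan\vartheta=\frac{1-p}{1+p}\sinh s$, and $|Z_{p,s}|$ lies between $1-p$ and $1+p$. We set
\[
\alpha:=ie^{-i\vartheta/2}/|Z_{p,s}|,\qquad \sD:=\e\alpha\partial_s .
\]
The leading part of $\kappa'[Z]f$ is $-\re(\overline\psi f_{ss})/|Z_s|^2$. Hence, if $\|\omega\|_{j+2}\le\e$, the operator $\mathcal Lf:=\re f-\e^2\kappa'[Z_p+\omega]f$ satisfies
\begin{equation}\label{eq:L}
\|\mathcal Lf-\re(1-\sD^2)f\|_{i,\e}\le C\e\|f\|_{i+2,\e},\qquad 0\le i\le j .
\end{equation}
Such operators have an approximate cokernel which is concentrated at the tip. To remove it, we fix an even function $0\le\theta_0\in C_c^\infty(\{1/4<|t|<1/2\})$, $\theta_0\ne0$, and put
\[
\theta(s):=\theta_0(s/\e),\qquad c_p:=(1+p)\int_0^\infty\theta_0(t)\cos((1+p)t)\,dt>0 .
\]

\begin{lemma}\label{L:1}
Let $\mathcal L$ satisfy \eqref{eq:L} and let $\e$ be small. For each real $F\in X^j$ there is a unique pair $(f,\mu)\in\cH^{j+2}\times\R$ with $\mathcal Lf=F+\mu\theta$. Moreover,
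\[
\|f\|_{j+2,\e}+|\mu|\le C\e^{-3/4}\|F\|_{j,\e}.
\]
\end{lemma}
\begin{proof}
Let $\Theta(s):=\int_0^sds/\alpha$. Then $(\re\Theta)_s$ is comparable to $\tanh s$. The equations $(1\pm\sD)u_\pm=F$ are solved by
\[
u_+(s)=\frac1\e\int_0^se^{(\Theta(s')-\Theta(s))/\e}F\,d\Theta(s'),\qquad
u_-(s)=\frac1\e\int_s^{\infty\cdot\operatorname{sign}s}e^{(\Theta(s)-\Theta(s'))/\e}F\,d\Theta(s'),
\]
provided $u_-$ is continuous at $0$. This is the condition
\[
J(F):=\int_\R e^{-\Theta/\e}F\,d\Theta=0 .
\]
Schur's test gives $\|u_\pm\|_0\le C\e^{-1/2}\|F\|_0$. By symmetry $J(F)\in i\R$, and
\[
|J(F)|\le C\e^{1/4}\|F\|_0,\qquad J(\theta)=-2ic_p\e+O(\e^2).
\]

\emph{Existence.} Choose $\mu$ with $J(F+\mu\theta)=0$. Then $|\mu|\le C\e^{-3/4}\|F\|_0$ and $\|\mu\theta\|_{j,\e}\le C\e^{-1/4}\|F\|_0$. Form $u_\pm$ with right-hand side $F+\mu\theta$ and put $u:=u_++u_-$. We have $\sD u=u_--u_+$ and $(1-\sD^2)u=2(F+\mu\theta)$, so that $\|u\|_{j+2,\e}\le C\e^{-3/4}\|F\|_{j,\e}$. Since $[P,\sD^2]=O(\e^2)$, the function $f:=Pu$ solves the equation up to an error $O(\e^{1/4})\|F\|_{j,\e}$. A Neumann series removes this error.

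\emph{Uniqueness.} Let $\mathcal Lf=\mu\theta$. Because $f=Pf$, we have
\[
(1-\sD)(1+\sD)f=2\mu P\theta+R,\qquad \|R\|_0\le C\e\|f\|_{2,\e}.
\]
The function $(1+\sD)f$ decays, so it is the function $u_-$ for this right-hand side, and $J(2\mu P\theta+R)=0$. The wave packet $e^{-\Theta/\e}/\alpha$ oscillates with a positive frequency of order $1/\e$. By non-stationary phase, $J(P\theta)=J(\theta)+O(\e^2)$. Thus $\|\mu\theta\|_0\le C\e^{3/4}\|f\|_{2,\e}$, and therefore
\[
\|(1+\sD)f\|_{1,\e}\le C\e^{1/4}\|f\|_{2,\e}.
\]
At a frequency $k\le0$, the symbol of $1+\sD$ has real part at least $1+c\e|k|$. Since $f=Pf$, the semiclassical elliptic estimate yields $\|f\|_{2,\e}\le C\|(1+\sD)f\|_{1,\e}$. Hence $f=0$ and $\mu=0$.
\end{proof}

\begin{prop}\label{P:1}
For small $\e$ and $p\in[0,p_1]$, the relaxed problem
\begin{equation}\label{eq:RS}
\re\omega=\e^2\kappa[Z_p+\omega]+\mu\theta
\end{equation}
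has exactly one solution $(\omega,\mu)\in\cH^2\times\R$ with $\|\omega\|_2\le\e$. It depends continuously on $p$, and $\|\omega\|_j\le C\e^2$, $|\mu|\le C\e^j$ for every $j$. The regular fingers correspond exactly to the zeros of $\mu$.
\end{prop}
\begin{proof}
Let $\omega_0:=0$ and $\omega_{n+1}:=2\e^2P\kappa[Z_p+\omega_n]$. By induction, $\|\omega_n\|_j\le C\e^2$ and $\|\omega_{n+1}-\omega_n\|_j\le C\e^{2n+2}$, with $C$ depending on $j$ and $n$. So $\omega_n$ solves \eqref{eq:S} up to an error $O(\e^{2n+2})$.

Fix $n\ge j+2$. On the ball $\|\omega-\omega_n\|_{j+2,\e}\le\e^{2n+1}$ we have $\|\omega\|_{j+2}\le C\e^2$, so \eqref{eq:L} holds there. We invert $\re(1-\sD^2)$ by Lemma \ref{L:1}. This turns \eqref{eq:RS} into a fixed point problem for a self-map of the ball with contraction constant $O(\e^{1/4})$. Existence, continuity, and the estimates follow.

The difference of two solutions solves a homogeneous equation whose operator satisfies \eqref{eq:L} with $j=0$. Lemma \ref{L:1} therefore gives uniqueness. Finally, a regular finger satisfies $\omega=2\e^2P\kappa$, and hence $\|\omega\|_2\le\e$.
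\end{proof}

We turn to \eqref{eq:E}. For $\e=0$ it reduces to $Tf=0$, where
\[
Tf:=\im\big(f_s-\Lambda\overline{Z_{p,s}}f\big)=-\frac2{\cosh s}\re\Big(\zeta f_\zeta-\Lambda\frac{p+\zeta}{1+\zeta}f\Big).
\]
Let $S_p(\zeta):=Z_p(1/\zeta)=p\log\zeta+(1-p)\log(1+\zeta)$, and define
\[
\Upsilon(\zeta):=e^{\Lambda Z_p(\zeta)}\int_0^\zeta e^{-\Lambda Z_p(\zeta')}\frac{1-\zeta'}{\zeta'(1+\zeta')}\,d\zeta',\qquad
\beta_p:=\frac{\Gamma((1-p)\Lambda+1)}{(1+p)\,\Gamma(-p\Lambda)\,\Gamma(\Lambda+1)} .
\]
The function $\Upsilon$ is holomorphic in $\mathbb C\setminus(-\infty,-1]$.

\begin{lemma}\label{L:2}
For $\Lambda\ge1$ and $p\in[0,p_1]$, the operator $T$ maps $\R\oplus\cH^{j+1}$ onto the real functions in $X^j$. Its kernel is spanned by
\[
f_p(\zeta):=e^{\Lambda S_p(\zeta)}+\beta_p\Upsilon(1/\zeta).
\]
\end{lemma}
\begin{proof}
Given $F$, let $H$ be the sum of $-(1+i\xi)P[F\cosh s/(1+i\xi)]$ and a real constant, chosen so that $\re H=-\frac12F\cosh s$. Then $H/\cosh s\in X^j$. By Liouville's theorem, $Tf=F$ holds if and only if
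\begin{equation}\label{eq:ode0}
\zeta f_\zeta-\Lambda\frac{p+\zeta}{1+\zeta}f=H+a\,\frac{1-\zeta}{1+\zeta}\qquad\text{for some }a\in\R .
\end{equation}
The homogeneous equation has the solution $e^{\Lambda S_p}=\zeta^{p\Lambda}(1+\zeta)^{(1-p)\Lambda}$.

If $p\Lambda$ is not an integer, then for each $a$ exactly one solution of \eqref{eq:ode0} is holomorphic in $\D$. If $p\Lambda$ is an integer, then $e^{\Lambda S_p}$ is holomorphic and there is one solvability condition. This condition determines $a$, because no Taylor coefficient of $(1-\zeta)(1+\zeta)^{-(1-p)\Lambda-1}$ vanishes. On the circle, \eqref{eq:ode0} is a first order equation in $s$ which is damped at the rate $(1-p)\Lambda>\tau$ as $|s|\to\infty$. Hence $f\in\R\oplus\cH^{j+1}$. Thus $T$ is onto and its kernel is one-dimensional.

The function $\Upsilon(1/\zeta)$ solves \eqref{eq:ode0} with $H=0$ and $a=1$. For non-integer $p\Lambda$ it differs from the holomorphic solution by $-Ie^{\Lambda S_p}$, where $I$ is the finite part of
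\[
\int_0^\infty\zeta^{-p\Lambda-1}(1+\zeta)^{-(1-p)\Lambda-1}(1-\zeta)\,d\zeta .
\]
Euler's Beta integral gives $I=1/\beta_p$. For integer $p\Lambda$ we have $\beta_p=0$. In both cases $f_p$ is holomorphic in $\D$.
\end{proof}

\begin{prop}\label{P:2}
Let $Z=Z_p+\omega$ be a regular finger, let $\Lambda$ range over a compact subset of $[1,\infty)$, and let $\e$ be small. There are $(f,\varpi,\mu_1)$, depending continuously on $\Lambda$, such that
\begin{equation}\label{eq:RE}
\re\varpi=\e^2\kappa'[Z]f+\mu_1\theta,\qquad \im\big(f_s-\varpi_s-\Lambda\overline{Z_s}f\big)=0 ,
\end{equation}
and $\|f-f_p\|_j+\|\varpi\|_j\le C\e^2$, $|\mu_1|\le C\e^j$ for every $j$.
\end{prop}
\begin{proof}
Put $v:=f-\varpi$. The first equation reads $\mathcal Lf=\re v+\mu_1\theta$. By Lemma \ref{L:1} it defines $f=\cR v$ and $\mu_1=\mu_1[v]$, where $\cR$ is the identity on constants. With the second order operator $\mathcal K:=2P\kappa'[Z]$, uniqueness gives
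\begin{equation}\label{eq:exp}
\cR v=\sum_{i<n}\e^{2i}\mathcal K^iv+\e^{2n}\cR\mathcal K^nv,\qquad \mu_1[v]=\e^{2n}\mu_1[\mathcal K^nv].
\end{equation}
Taking $n=1$, we get $\|\cR v-v\|_{j,\e}\le C\e^{1/4}\|v_s\|_{j,\e}$ for $j\ge1$. Taking $n$ large, we get $\|\cR v-v\|_j\le C\e^2\|v\|_{j'}$ for some $j'$ depending on $j$.

The second equation in \eqref{eq:RE} is $Tv=\mathcal Ev$, where $\mathcal Ev:=\Lambda\im(\overline{Z_s}\cR v-\overline{Z_{p,s}}v)$. Let $T^{-1}$ be the right inverse of $T$ whose values are orthogonal to $f_p$ in $L_2(-1,1)$. It depends continuously on $(p,\Lambda)$. We set
\[
v:=\sum_{i\ge0}(T^{-1}\mathcal E)^if_p .
\]
The operator $T^{-1}\mathcal E$ is $O(\e^{1/4})$ for the norm $\|v\|_{j,\e}+\|v_s\|_{j,\e}$, so the series converges. This operator is also $O(\e^2)$ for the norms $\|\cdot\|_j$, with a finite loss of derivatives. We use the second bound for the first $n$ terms. The tail is then $O(\e^{2n})$ in $\|\cdot\|_{j,\e}$, and hence $O(\e^{2n-j})$ in $\|\cdot\|_j$. Thus $\|v-f_p\|_j\le C\e^2$, and \eqref{eq:exp} gives the remaining estimates.
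\end{proof}

\section{The proof of Theorem \ref{T:1}}
Let $(\omega,\mu)$ be as in Proposition \ref{P:1}, with $p\in(0,p_1]$. We determine the sign of $\mu$. From now on $o(1)$ refers to the limit $N\to\infty$, which implies $\e\to0$.

\subsection{An equation in the fluid domain}
On $\Gamma$ we have $d\overline z/dz=-\psi^{-2}$ and $\kappa=\psi_z$. Equation \eqref{eq:RS} says that $z+\overline z=2W+2\e^2\kappa+2\mu\theta$. Differentiating along $\Gamma$, we obtain
\begin{equation}\label{eq:psi}
2\e^2\psi_{zz}=G-\psi^{-2}-2\mu\theta_z,\qquad G:=1-2W_z=\frac{p+\zeta-\zeta(1+\zeta)\omega_\zeta}{1+p\zeta-\zeta(1+\zeta)\omega_\zeta}.
\end{equation}
The function $G$ is holomorphic in $\D$ and $O(\e^2)$-close to $G_p:=(p+\zeta)/(1+p\zeta)$. It satisfies $G(0)=p$ and $G(1)=1$. Its only zero, the turning point, is real and equals $\zeta_*=-p(1+O(\e^2))$.

We work in the lower half-disc, which corresponds to the upper half of the channel. There we use the coordinate
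\[
\chi(\zeta):=\int_1^\zeta G^{3/4}\,dZ,\qquad \chi_*:=\chi(\zeta_*),\qquad r:=|\chi-\chi_*| .
\]
The function $W$ maps the half-disc onto a strip. On the boundary, and hence everywhere, the argument of $d\chi/dW=2G^{3/4}/(1-G)$ lies in $[-3\pi/4-C\e^2,C\e^2]$. So $\chi$ is univalent. Its image is bounded by the following curves:
\begin{itemize}
\item the half-line $[0,\infty)$, which is the image of the axis;
\item the rays $\chi_*+[0,\infty)$ and $\chi_*+e^{i\pi/4}[0,\infty)$, which form the image of the wall;
\item the image $\cC$ of the interface, whose tangent angle is $\pi/2-\vartheta/2+O(\e^2)$.
\end{itemize}
The arc $\cC$ leaves $0$ vertically, and its bounded parts are strictly concave. The point $\chi_*$ is bounded and lies to the right of $\cC$, at a distance at least $c$. The residue at $\zeta=0$ gives
\begin{equation}\label{eq:res}
\im\chi_*=\pi p^{3/4}=\pi N\e .
\end{equation}

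Let $K_0$ be a large constant, and let $\widehat\chi$ be the point of the segment $[0,\chi_*]$ with $r=K_0\e$. Put $\chi_0:=\re\chi_*+\im\chi_*$. Choose $\chi_1\in\cC$ with $\re\chi_1=\re\chi_*+c_0$, where the constant $c_0>0$ is so small that $\arg(\chi_1-\chi_*)\ge\max\{\arg\chi_*,\pi/4\}+c$. We define:
\begin{itemize}
\item $\Sigma_0$, the triangle with vertices $0$, $\widehat\chi$, $\chi_0$;
\item $\Sigma_1$, the convex hull of $\widehat\chi$ and of the arc $\cC_1\subset\cC$ from $0$ to $\chi_1$.
\end{itemize}
Both sets lie in the closure of the image of $\chi$, and both contain the segment $L:=[0,\widehat\chi]$. Each lies in a cone with vertex $\chi_*$ and opening at most $\pi-c$. Therefore $r\ge cK_0\e$ on $\Sigma_i$, and
\begin{equation}\label{eq:cone}
r(\widetilde\chi)\ge c\big(r(\chi)+|\chi-\widetilde\chi|\big)\qquad\text{for }\chi\in\Sigma_i,\ \widetilde\chi\in[0,\chi].
\end{equation}

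From now on a prime denotes $d/d\chi$. Thus $z'=G^{-3/4}$, and we set $b:=G'/G$. On $\Sigma_0\cup\Sigma_1$ we have $|\zeta|\ge cp$ and $|1+\zeta|\ge c$, and $|G|$ is comparable to $|\zeta-\zeta_*|\le C|\zeta|$. Integrating $\chi_\zeta$ from $\zeta_*$ gives $r\le C|G|^{7/4}/|\zeta|$. Consequently,
\begin{equation}\label{eq:geo}
\begin{gathered}
|b|+|z'|\le C/r,\qquad |b'|+|z''|\le C/r^2,\\
|G|\ge c\max\{(pr)^{4/7},r^{4/3}\},\qquad |\zeta|\ge c\max\{p,r^{4/3}\}.
\end{gathered}
\end{equation}

Writing $\psi=G^{-1/2}(1+u)$, we transform \eqref{eq:psi} into
\begin{equation}\label{eq:u}
\e^2\Big[u''-\frac b4u'-\Big(\frac{b'}2+\frac{b^2}8\Big)(1+u)\Big]=\frac{1-(1+u)^{-2}}2-\frac{\mu\theta_z}{G}.
\end{equation}
On $\cC_1$ we have $|u|+\e|u'|\le C\e^2$, by \eqref{eq:psi} and Proposition \ref{P:1}. By symmetry, $u(0)$ and $u'(0)$ are real.

\subsection{Two solutions}
\begin{lemma}\label{L:3}
Let $i\in\{0,1\}$, and let $\rho>0$ be a weight on $\Sigma_i$ with $|\nabla\log\rho|\le C/r$. Let $K_0$ be large, and let $F$ be holomorphic with $|F|\le(\e/r)^{1/2}\rho$. Then the problem
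\[
\e^2y''-y=F\ \text{ in }\Sigma_i,\qquad y(0)=a_0,\qquad (y+\e y')(\chi_i)=a_1,
\]
with $|a_0|\le\rho(0)$ and $|a_1|\le\rho(\chi_i)$, has a unique solution, and $|y|+\e|y'|\le C\rho$. The same is true on the arc $\cC_1$.
\end{lemma}
\begin{proof}
The functions $y_\pm:=\e y'\pm y$ satisfy $\e y_\pm'\mp y_\pm=F$. We integrate $y_+$ along segments from $\chi_i$. Then we integrate $y_-$ along segments from $0$, with $y_-(0)=y_+(0)-2a_0$.

Suppose first that the direction of a segment stays away from the vertical. Then the kernel is bounded by $\e^{-1}e^{-c|\chi-\widetilde\chi|/\e}$. This decay dominates the variation of $\rho$, since $r\ge cK_0\e$.

The only other segments start at $0$ and end near $0$. There $r\ge c$ and $\re\chi\ge c|\chi|^2$. The kernel then has integral at most $C\e^{-1/2}$, which is compensated by the factor $(\e/r)^{1/2}$. This last bound also holds when we integrate along $\cC_1$.
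\end{proof}

The source $\mu\theta_z$ is supported near the tip. We remove it by means of the following observation. Suppose that $y$ vanishes for $s\ge\e/2$ and that
\[
\e^2y''-y=\mu\theta_z+O(\e)\big(|y|+\e|y'|+|\mu|/\e\big)\qquad\text{for }0\le s\le\e/2 .
\]
On this arc $\chi=i(1+p)s+O(\e^2)$. Integrating the equation for $y+\e y'$, we find
\begin{equation}\label{eq:src}
|y(0)|\le C|\mu|/\e,\qquad \im(y+\e y')(0)=-(c_p+O(\e))\,\mu/\e .
\end{equation}

Let $u_1$ be the solution on $\cC_1$ of \eqref{eq:u} without the source which agrees with $u$ for $s\ge\e/2$. Then \eqref{eq:src} applies to $u_1-u$.

Next we use Lemma \ref{L:3} with $\rho=(\e/r)^{3/2}$. By \eqref{eq:geo}, equation \eqref{eq:u} without the source has the form
\[
\e^2u''-u=O(\e^2/r^2)+O(\e/r)\big(|u|+\e|u'|\big)+O(u^2).
\]
For large $K_0$ it is therefore solved in $\Sigma_0$ and in $\Sigma_1$ by a contraction. In $\Sigma_1$ we take the boundary data of $u_1$. By uniqueness on $\cC_1$, we obtain a holomorphic extension of $u_1$. In $\Sigma_0$ we take $a_0=u(0)$ and $a_1=0$. This gives a solution $u_0$ which is real on $[0,\chi_0]$. Both solutions satisfy
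\begin{equation}\label{eq:ui}
|u_i|+\e|u_i'|\le C(\e/r)^{3/2}\qquad\text{in }\Sigma_i .
\end{equation}

To follow differences of solutions along $L$, we use variation of constants. Let $B(0)=1$, and suppose that $\beta:=-2B'/B$ satisfies $|\beta|\le C/r$ and $|\beta'|\le C/r^2$. Suppose further that
\[
\e^2(y''+\beta y')=\big(1+O((\e/r)^{3/2})\big)y+F\qquad\text{on }L .
\]
Put $Y:=Be^{\chi/\e}$ and $a_\pm:=\frac12e^{-\chi/\e}\big(y/B\pm\e(y/B)'\big)$. Then $y=Y(a_++a_-)$ and
\begin{equation}\label{eq:voc}
\e a_+'=\Phi,\qquad \e a_-'+2a_-=-\Phi,\qquad \Phi=\frac F{2Y}+O\big((\e/r)^{3/2}\big)(a_++a_-).
\end{equation}
Note that $\e^{-1}\int_{[0,\chi]}(\e/r)^{3/2}\,|d\chi|\le C(\e/r(\chi))^{1/2}$.

We apply this to $d:=u_1-u_0$, with $B=G^{1/8}$ and $F=0$, and we set $\cA:=a_+(0)$. Since $u_0$ and $u$ have real Cauchy data at $0$, \eqref{eq:src} yields
\begin{equation}\label{eq:Amu}
\im\cA=-\tfrac12(c_p+O(\e))\,\mu/\e,\qquad |a_-(0)|\le C|\cA| .
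\end{equation}
Gronwall's lemma, applied to \eqref{eq:voc}, then gives
\begin{equation}\label{eq:d}
d=\cA\,G^{1/8}e^{\chi/\e}\Big(1+O\big((\e/r)^{1/2}+e^{-c|\chi|/\e}\big)\Big)\qquad\text{on }L .
\end{equation}

\subsection{The turning point}
\begin{lemma}\label{L:4}
There is a constant $C_0\in\R\setminus\{0\}$ such that, for some $\Xi=\Xi(\e,p)>0$,
\[
\cA=C_0\,\Xi\,\big(e^{i\pi(4/7-N)}+o(1)\big).
\]
Moreover, for each fixed large $K$, the point $\chi_K\in L$ with $r=K\e$ satisfies $\liminf_{N\to\infty}|d(\chi_K)|>0$.
\end{lemma}
\begin{proof}
Let $t:=(\chi-\chi_*)/\e$, with $\arg t\in[-7\pi/4,0]$. For bounded $t$ we have $G=g_*t^{4/7}(1+o(1))$ with $g_*>0$, and the same holds for the derivatives. So \eqref{eq:u} tends to
\begin{equation}\label{eq:in}
U_{tt}-\frac{U_t}{7t}+\frac{12}{49t^2}(1+U)=\frac{1-(1+U)^{-2}}2 .
\end{equation}

\emph{The limit solutions.} We use the contraction above, now integrating along rays to infinity. It shows that \eqref{eq:in} has exactly one solution with $|U|+|U_t|=O(|t|^{-3/2})$ in any convex sector, far from the origin, which contains the direction $-i$ in its interior. These solutions fit together to a function $U$ defined for large $t$ with $|\arg(it)|<\pi$.

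Equation \eqref{eq:in} is real and invariant under $t\mapsto-t$. Hence $U(-t)=\overline{U(\overline t)}$ is the corresponding solution for the direction $+i$. The rescaled sets $\Sigma_0$ and $\Sigma_1$ tend to convex sectors which contain the directions $-i$ and $+i$, respectively. By \eqref{eq:ui} and compactness, $u_0\to U(t)$ and $u_1\to U(-t)$.

\emph{Their difference.} The function $U(-t)-U(t)$ is bounded in the sectors $|\arg(-t)|\le\pi/2-c$, and it is imaginary on the negative axis. It solves a linear equation. By the Liouville--Green approximation \cite[Chapter 6]{O},
\begin{equation}\label{eq:St}
U(-t)-U(t)=iC_0(-t)^{1/14}e^{t}\big(1+O(|t|^{-1/2})\big),\qquad C_0\in\R .
\end{equation}

Assume that $C_0=0$. Then $U(t)=U(-t)$, so $U$ extends to an even function which is holomorphic at infinity. Put $t=\frac47x^{7/4}$. The function $\Psi:=x^{-1/2}(1+U)$ is then given by a convergent series $\sum_{n\ge0}k_nx^{-(7n+1)/2}$ with $k_0=1$. Equation \eqref{eq:in} becomes
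\[
\Psi=x^{-1/2}(1-2\Psi_{xx}/x)^{-1/2}.
\]
Comparing coefficients shows that all $k_n$ are positive and that $k_{n+1}\ge\frac14(7n+1)(7n+3)k_n$. This contradicts convergence. Hence $C_0\neq0$.

\emph{Matching.} The last assertion of the lemma follows from \eqref{eq:St}. On $L$ we have $t^{1/14}=e^{-i\pi/14}(-t)^{1/14}$. Comparing \eqref{eq:d} and \eqref{eq:St} at $\chi_K$, we get
\[
\cA\,g_*^{1/8}e^{-i\pi/14}e^{\chi_*/\e}=iC_0\big(1+O(K^{-1/2})+o(1)\big).
\]
Since $K$ is arbitrary and $\frac12+\frac1{14}=\frac47$, the formula for $\cA$ follows from \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T:1}}]
We combine \eqref{eq:Amu} with Lemma \ref{L:4}. Suppose that $N$ is large and has distance at least $\delta/2$ from $\mathbb Z+4/7$. Then $\mu$ is nonzero and has the sign of $C_0\sin\pi(N-4/7)$. In view of Proposition \ref{P:1}, this proves (i).

For fixed $\e$, the function $\mu$ is continuous in $p$, and it takes opposite signs at $N=n+4/7\pm\delta/2$. It therefore has a zero between these values, which proves (ii).
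\end{proof}

\section{Instability of the fingers}
We now assume that $Z$ is a regular finger. Then $\mu=0$ and $u_1=u$. By \eqref{eq:Amu} and Lemma \ref{L:4},
\begin{equation}\label{eq:Areal}
\cA\in\R\setminus\{0\}.
\end{equation}
We will show that the sign of $\mu_1$ in Proposition \ref{P:2} is governed by an explicit function.

Let $\sigma_p:=e^{\Lambda Z_p}+\beta_p\Upsilon+G_pf_p$. This is the holomorphic extension of $\overline{f_p}+G_pf_p$ from the circle to the lower half-disc. We define
\begin{align*}
D_p(\Lambda)&:=p^{\frac14+\frac32\Lambda}\,\im\int_1^{-p}G_p^{-1/4}e^{\Lambda Z_p/2}\,d\sigma_p\qquad\text{for }p\in(0,1),\\
D_0(\Lambda)&:=\Lambda\re\int_0^\pi(1+e^{-iy})^{-1/4}e^{3i\Lambda y/2}\,dy ,
\end{align*}
where the first path runs through the lower half-disc.

\begin{prop}[Dispersion relation]\label{P:3}
Fix $\Lambda\ge1$. Along any sequence of regular fingers with $N\to\infty$ and $p\to p_\infty\in[0,p_1]$, we have
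\[
\mu_1(\Lambda)=-\frac{3\cA}{2c_p}\,e^{-\Lambda Z(1)/2}\,p^{-\frac14-\frac32\Lambda}\big(D_{p_\infty}(\Lambda)+o(1)\big).
\]
\end{prop}
\begin{proof}
\emph{Step 1: A system of differential equations.} On $\Gamma$ put
\[
\sigma:=\overline f+\psi^{-2}f=2\re(\overline\psi f)/\psi,\qquad \nu:=\psi^3\sigma_z,\qquad v:=f-\varpi .
\]
Varying the identities $\psi^{-2}=-d\overline z/dz$ and $\kappa=\psi_z$ gives $\kappa'[Z]f=\frac12\nu_z+\psi_{zz}f$. In view of \eqref{eq:psi}, the system \eqref{eq:RE} becomes
\[
2\re v=\sigma+(1-G)f-\e^2\nu_z-2\mu_1\theta,\qquad 2i(\im v)_z=-\Lambda\sigma .
\]
Consequently,
\[
\e^2\nu_{zz}=\sigma_z-\Lambda\sigma+h-2\mu_1\theta_z,\qquad h:=\big((1-G)f-2v\big)_z .
\]
The function $h$ is holomorphic in $\D$ and real on the axis. Away from $\zeta=-1$ it is uniformly bounded, together with its derivatives.

We separate the slow and the fast variable by setting
\[
\varsigma:=\sigma-\e^2\nu_z-\Lambda\e^2\nu,\qquad q:=G^{3/2}\nu .
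\]
With $\widetilde h:=h-2\mu_1\theta_z$, we obtain
\begin{equation}\label{eq:sys}
\begin{aligned}
\e^2\big[q''+(\Lambda z'-\tfrac94b)q'+b_1q\big]&=(1+u)^{-3}q-\Lambda\varsigma+\widetilde h,\\
\varsigma'&=z'(\Lambda\varsigma-\widetilde h)+\Lambda^2\e^2(z')^3q .
\end{aligned}
\end{equation}
Here $b_1=O(r^{-2})$ is holomorphic, real on the axis, and independent of $u$.

\emph{Step 2: Two solutions.} Let $\widehat\sigma$ solve $\widehat\sigma_z=\Lambda\widehat\sigma-h$, with $\widehat\sigma=\varsigma$ at the tip, and put $\widehat q:=\widehat\sigma_z$. Then
\begin{equation}\label{eq:slow}
\widehat\sigma=C_\e e^{\Lambda z}+e^{\Lambda z}\int_z^{+\infty}he^{-\Lambda z}\,dz ,
\end{equation}
and the last term is holomorphic in $\D$. By Proposition \ref{P:2}, $h$ and the value at the tip converge to the corresponding data for $\e=0$ and $p=p_\infty$. For these data the solution is $\sigma_{p_\infty}$. Hence $\widehat\sigma\to\sigma_{p_\infty}$ and $C_\e\to1$.

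Let $E:=|e^{\Lambda z}|$, which is comparable to $|\zeta|^{-\Lambda}$. By \eqref{eq:geo},
\[
|\widehat\sigma|+|\widehat q|+r|\widehat q'|+r^2|\widehat q''|\le CE,\qquad |\nabla\log E|\le C/r .
\]
On $\cC_1$ the differences $q-\widehat q$ and $\varsigma-\widehat\sigma$ are $O(\e^2)$, together with their derivatives.

Now consider \eqref{eq:sys} in $\Sigma_i$, without the source and with $u_i$ in place of $u$. If $|q|\le CE$, then the second equation and \eqref{eq:cone} give $|\varsigma-\widehat\sigma|\le C(\e/r)^2E$. For $y:=q-\widehat q$, the first equation then reads
\[
\e^2y''-y=O\big((\e/r)^{3/2}\big)E+O(\e/r)\big(|y|+\e|y'|\big).
\]
We apply Lemma \ref{L:3} with $\rho=(\e/r)E$, enlarging $K_0$ if necessary. As in Section 4, a contraction yields solutions $(q_i,\varsigma_i)$ in $\Sigma_i$ with
\begin{equation}\label{eq:qi}
|q_i-\widehat q|+\e|(q_i-\widehat q)'|\le C(\e/r)E .
\end{equation}
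The pair $(q_1,\varsigma_1)$ agrees with $(q,\varsigma)$ on $\cC_1$ for $s\ge\e/2$. The pair $(q_0,\varsigma_0)$ has the same values as $(q,\varsigma)$ at the tip and is real on $[0,\chi_0]$.

\emph{Step 3: The resonance.} Let $y:=q_1-q_0$ and $\eta:=\varsigma_1-\varsigma_0$. On $L$, equation \eqref{eq:voc} holds for $y$ with
\[
B=G^{9/8}e^{-\Lambda(z-Z(1))/2},\qquad F=F_1-\Lambda\eta,\qquad F_1:=\big((1+u_1)^{-3}-(1+u_0)^{-3}\big)q_0 .
\]
Put $\cB:=a_+(0)$. Near the tip, $\varsigma_1-\varsigma=-2\mu_1\theta+O(\e\mu_1)$. So \eqref{eq:src} applies to $q_1-q$, with $2\mu_1$ in place of $\mu$. It gives
\begin{equation}\label{eq:Bmu}
\im\cB=-(c_p+O(\e))\,\mu_1/\e,\qquad |a_-(0)|\le C|\cB|,\qquad |\eta(0)|\le C\e|\cB| .
\end{equation}
The second equation in \eqref{eq:sys} then shows that
\[
|\eta/Y|\le C\e|\cB|e^{-c|\chi|/\e}+C(\e/r)^3\sup_{[0,\chi]}(|a_+|+|a_-|).
\]
The term $F_1$ oscillates exactly like $Y$. Indeed, by \eqref{eq:ui}, \eqref{eq:d}, and \eqref{eq:qi},
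\[
\frac{F_1}Y=-3\cA\,G^{-1}e^{\Lambda(z-Z(1))/2}\Big(\widehat q+O\big((\e/r)^{1/2}+e^{-c|\chi|/\e}\big)E\Big).
\]

Set $M:=\e^{-1}|\cA|\,p^{-1/4-3\Lambda/2}$. We use \eqref{eq:geo} and split $L$ at $r=p^{3/4}$. This shows that
\[
\frac{|\cA|}\e\int_{[0,\chi_*]}|G|^{-1}E^{3/2}\,|d\chi|\le CM .
\]
It also shows that the part $r\le K\e$ of this integral, for fixed $K$, and the error terms in $F_1/Y$ contribute only $o(M)$. Gronwall's lemma gives $|a_+|+|a_-|\le C(|\cB|+M)$ on $L$. Hence
\begin{equation}\label{eq:aK}
a_+(\chi_K)=\cB-\frac{3\cA}{2\e}e^{-\Lambda Z(1)/2}\int_0^{\chi_*}G^{-1}e^{\Lambda z/2}\widehat q\,d\chi+\big(O(K^{-1/2})+o(1)\big)(|\cB|+M).
\end{equation}

The left-hand side of \eqref{eq:aK} is negligible. By \eqref{eq:qi}, we have $|a_+|\le CE/|Y|$. By \eqref{eq:d} and the last assertion of Lemma \ref{L:4}, we have $|e^{-\chi/\e}|\le C_K|\cA||G|^{1/8}$ at $\chi_K$. Therefore
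\[
|a_+(\chi_K)|\le C_K|\cA||G|^{-1}E^{3/2}\le C_KMN^{-3/7}=o(M).
\]
Since $K$ is arbitrary and $G^{-1}\widehat q\,d\chi=G^{-1/4}d\widehat\sigma$, we conclude that
\begin{equation}\label{eq:B}
\cB=\frac{3\cA}{2\e}e^{-\Lambda Z(1)/2}\int_1^{\zeta_*}G^{-1/4}e^{\Lambda Z/2}\,d\widehat\sigma+o(M).
\end{equation}

\emph{Step 4: The limit.} By \eqref{eq:Areal}, only the imaginary part of the integral in \eqref{eq:B} enters $\im\cB$. The integrand is real on $(0,1]$, so we may replace the path by the half-circle $\zeta=|\zeta_*|e^{-iy}$, $0\le y\le\pi$.

If $p_\infty>0$, all terms converge, and the imaginary part of the integral, multiplied by $p^{1/4+3\Lambda/2}$, tends to $D_{p_\infty}(\Lambda)$. If $p_\infty=0$, then on the half-circle $G/p\to1+e^{-iy}$ and $z+\log p\to iy$. The last term in \eqref{eq:slow} stays bounded and is negligible, so the limit is $D_0(\Lambda)$. The proposition now follows from \eqref{eq:Bmu}.
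\end{proof}

It remains to show that the dispersion relation has positive roots.

\begin{lemma}\label{L:5}
Let $p\in[0,1)$ and $\Lambda_n:=\frac16+\frac23n$. Then $(-1)^nD_p(\Lambda_n)>0$ for all large $n$.
\end{lemma}
\begin{proof}
Let $p>0$. In this proof constants may depend on $p$. The map $Z_p$ sends the lower half-plane conformally onto the strip $0<\im z<\pi$, slit along $\{\im z=p\pi,\ \re z\le x_-\}$. The turning point $-p$ is sent to $x_*+i\pi$. Here
\[
x_-=p\log p+(1-p)\log(1-p)<x_*=-\log p+(1-p)\log(1-p).
\]
We split the integral in $D_p$ according to
\[
\sigma_p=e^{\Lambda Z_p}+\beta_p\big(\Upsilon(\zeta)+G_p\Upsilon(1/\zeta)\big)+G_pe^{\Lambda S_p}.
\]
Each term is real on the positive axis. For each of them, the path may therefore start anywhere on that axis.

\emph{The first term.} We integrate over the vertical segment $\ell$ from $x_*$ to $x_*+i\pi$. Near its end, $G_p$ is asymptotic to a positive multiple of $z-x_*-i\pi$. The endpoint expansion of a Fourier integral \cite[Chapter 3]{O} gives the contribution
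\begin{equation}\label{eq:main}
c\,\Lambda^{1/4}e^{3\Lambda x_*/2}\Big(\cos\Big(\frac{3\pi}2\Lambda-\frac\pi4\Big)+o(1)\Big)\qquad\text{as }\Lambda\to\infty,
\end{equation}
with $c>0$. The cosine equals $(-1)^n$ at $\Lambda_n$. The same expansion applies to $D_0$, which settles the case $p=0$. We show that the other two terms are exponentially smaller than \eqref{eq:main}.

\emph{The second term.} In the slit strip,
\[
\Upsilon=\int_z^{+\infty}e^{\Lambda(z-\widetilde z)}\,\frac{1-\widetilde\zeta}{1+p\widetilde\zeta}\,d\widetilde z ,
\]
where the path is horizontal and $\widetilde z=Z_p(\widetilde\zeta)$. The singularity of the integrand at the end of the slit is integrable. So $\Upsilon(\zeta)$ and $\Upsilon(1/\zeta)$ are bounded on $\ell$, uniformly in $\Lambda\ge1$. By their differential equations, the derivatives are $O(\Lambda)$. The reflection formula for the Gamma function gives
\[
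|\beta_p|\le(\Lambda+1)\int_0^1t^{p\Lambda}(1-t)^{(1-p)\Lambda}\,dt\le(\Lambda+1)e^{\Lambda x_-}.
\]
This term is therefore $O(\Lambda^2e^{\Lambda(x_*/2+x_-)})$.

\emph{The third term.} It suffices to find a path on which $\re(Z_p/2+S_p)<3x_*/2$.

Let $p<1/2$. The difference $x_*-(1-p)\log2$ is decreasing in $p\in(0,1/2]$ and vanishes at $p=1/2$, so it is positive. Thus $\ell$ lies ahead of the tip, which means that $|\zeta|<1$ on $\ell$. Since $\re S_p=\re Z_p+(1+p)\log|\zeta|$, the path $\ell$ will do.

Let $p\ge1/2$. We use a small half-circle around $0$, followed by the negative axis. For $\zeta=-t$ with $0<t\le p$, put $k:=(1-t)/(1-p)$. We have $\log t\le-(1-p)k$ and $(p-\frac12)k\ge\frac k2-1$. Therefore
\begin{align*}
\re\big(\tfrac12Z_p+S_p\big)-\tfrac32x_*&=(p-\tfrac12)\log t+\tfrac32(1-p)\log k+\tfrac32\log p\\
&\le(1-p)\big(1-\tfrac k2+\tfrac32\log k-\tfrac32\big)\\
&\le(1-p)\big(\tfrac32\log3-2\big)<0 .
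\end{align*}
By continuity, the strict inequality also holds on the half-circle if its radius is small.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T:2}}]
Suppose that the theorem is false. Then there is a sequence of regular fingers with $N\to\infty$ and $p\to p_\infty\in[0,p_1]$, each of which has fewer than $m$ eigenvalues in $(1,\infty)$. By Lemma \ref{L:5}, there is $n\ge2$ such that $D_{p_\infty}$ has alternating signs at $\Lambda_n,\dots,\Lambda_{n+m}$. By Proposition \ref{P:3} and \eqref{eq:Areal}, the same is eventually true of $\mu_1$.

Being continuous, $\mu_1$ has at least $m$ zeros in $(\Lambda_n,\Lambda_{n+m})$. At each of them, \eqref{eq:RE} coincides with \eqref{eq:E}. The normal displacement $\psi\sigma/2$ does not vanish identically, because $\sigma\to\sigma_{p_\infty}\not\equiv0$. These zeros are therefore eigenvalues, which is a contradiction.
\end{proof}

\begin{rem}
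The proof shows that every point in $(1,\infty)$ at which $D_{p_\infty}$ changes sign is a limit of eigenvalues. For $p_\infty=0$, Cauchy's Beta integral gives
\[
D_0(\Lambda)=\frac{\pi\Lambda\,\Gamma(3/4)}{\Gamma(1+\frac32\Lambda)\,\Gamma(\frac34-\frac32\Lambda)} .
\]
Hence fingers of large index and of width close to $1/2$ have growth rates close to $7/6,\ 11/6,\ 5/2,\dots$
\end{rem}

\end{document}
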